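\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\heat}{\mathcal{H}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\el}{\mathfrak{e}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[A minimax law for random zeros]{Random zeros under the heat flow and
repeated differentiation: a minimax law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a random polynomial of degree $N$ whose zeros have a limiting
distribution $\mu$ in the plane. Apply to it either the heat operator
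$\exp(-\frac{t}{2N}\partial^2)$, $t\in\C$, or about $tN$ differentiations,
$0\le t<1$. We show that, under a weak anti-concentration assumption, the new
zeros have a limiting distribution that depends only on $\mu$ and $t$. Its
potential is the value of an explicit minimax problem for contours.

As a consequence we prove the additive heat flow conjecture of Hall and Ho for
all deformations of bounded norm, Hermitian or not. In particular, the heat
flow turns the characteristic polynomial of a GUE matrix into a polynomial
whose zeros obey the circular law. We also find the limiting zeros of the high
derivatives of a polynomial with independent zeros, with no assumption of
rotation invariance.
\end{abstract}
\maketitle

\section{Introduction}

A good deal of recent work describes how the zeros of a polynomial of large
degree $N$ move when a differential operator is applied to it. The two main
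examples are the derivative of order proportional to $N$, and the heat operator
\[
\heat_t=\exp\Big(-\frac{t}{2N}\frac{\partial^2}{\partial w^2}\Big),\qquad t\in\C .
\]
For real zeros and $t>0$, both are governed by free convolution
(\cite{AGP,HK,K2}). For complex zeros, the initial limiting distribution does
not determine the outcome. The polynomial $w^N-1$ and the Kac polynomial have
the same limiting zero distribution, but the derivatives of the first are
monomials, while the zeros of a high derivative of the second fill a disk
(\cite{FY}). Likewise, the rescaled Hermite polynomial obeys the semicircle
law, and $\heat_{-1}$ maps it to $w^N$.

Hall and Ho \cite{HH} conjectured that characteristic polynomials of Gaussian
matrices never degenerate in this way. For $s>0$ and $\rho\in\C$ with
$|\rho|\le s$, let
\[
Z_N(s,\rho)=e^{i\theta}(\alpha W+i\beta W'),\qquad
\alpha^2=\tfrac12(s+|\rho|),\quad \beta^2=\tfrac12(s-|\rho|),\quad
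\rho=|\rho|e^{2i\theta},
\]
where $W,W'$ are independent GUE matrices with entries of variance $1/N$. Thus
$Z_N(1,0)$ is the Ginibre matrix and $Z_N(1,1)$ is the GUE matrix (the
parameter used in \cite{HH} is $\tau=s-\rho$). The additive \emph{heat flow
conjecture} says that, as far as the limiting zero distribution is concerned,
applying $\heat_t$ to the characteristic polynomial of $X_N+Z_N(s,\rho)$ has
the same effect as replacing $\rho$ by $\rho+t$. Here $X_N$ is Hermitian and
has a limiting spectral distribution. Hall and Ho proved an exact second moment
identity, and convergence at the level of holomorphic moments. Hall, Ho, Jalowy
and Kabluchko \cite{HHJK1} proved the analogous statement for polynomials with
independent coefficients, and powers of a fixed polynomial are treated in
\cite{HJK}.

We write $\mu_p$ for the empirical probability measure of the zeros of $p$. Our
first result settles the conjecture for deformations of bounded norm.

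\begin{thm}\label{thm:HH}
Let $s>0$ and $|\rho_0|,|\rho_1|\le s$. Let $X_N$ be deterministic complex
$N\times N$ matrices with $\sup_N\|X_N\|<\infty$, and put
\[
p_{j,N}(w)=\det\big(w-X_N-Z_N(s,\rho_j)\big),\qquad
q_N=\heat_{\rho_1-\rho_0}\,p_{0,N}.
\]
Then almost surely $\mu_{q_N}-\mu_{p_{1,N}}\to0$ weakly. If the $X_N$ are
Hermitian and their spectral distributions converge, then $\mu_{q_N}$ and
$\mu_{p_{1,N}}$ converge almost surely to the same deterministic limit.
\end{thm}

The theorem extends, by conditioning, to random $X_N$ that are independent of
the Gaussian matrices.

The second problem concerns polynomials with i.i.d.\ zeros of law $\mu$.
Kabluchko \cite{K1} showed that the zeros of the first derivative again have
the limit $\mu$. This was extended to almost $\log N$ derivatives in \cite{MV},
and to $o(N/\log N)$ derivatives, for large classes of $\mu$, in \cite{ANP}.
For $tN$ derivatives and rotation invariant $\mu$, a formula was predicted by
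O'Rourke and Steinerberger \cite{OS} and by Hoskins and Kabluchko \cite{HK}. It
has been established for other rotation invariant models
(\cite{FY,HK,COR,HHJK2,GNV}). Powers of a fixed polynomial were studied by the
saddle point method in \cite{BHS}. We know of no earlier limit theorem of this
kind for a general planar measure.

One theorem answers both questions. Let $\mu$ be a compactly supported
probability measure, and let $U_\mu$ be its logarithmic potential. For $t\ne0$,
a \emph{$t$-contour} is a polygonal path whose two ends are rays pointing in
the directions $-i\sqrt t$ and $i\sqrt t$. We define
\begin{align*}
\HH_t\mu(z)&=\inf_{\gamma\ t\text{-contour}}\ \sup_{w\in\gamma}
\Big\{U_\mu(w)+\Re\frac{(w-z)^2}{2t}\Big\},&&t\in\C\setminus\{0\},\\
\DD_t\mu(z)&=\inf_{\gamma\text{ around }z}\ \sup_{w\in\gamma}
\big\{U_\mu(w)-t\log|w-z|\big\},&&t\in[0,1).
\end{align*}
The second infimum is over polygonal Jordan curves with $z$ in their interior.

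For a monic polynomial $p$ with zeros $\lambda_1,\dots,\lambda_N$, write
$p^{[a]}(w)=p(w)/(w-\lambda_a)$. Given random monic polynomials $p_N$ of degree
$N$, put
\[
\pi_N(\eps)=\sup_\ell\ \PP\Big[\max_a|\ell(p_N^{[a]})|>e^{\eps N}|\ell(p_N)|\Big],
\]
where $\ell$ runs over the linear functionals on polynomials. We call $(p_N)$
\emph{non-degenerate} if $\sum_N\pi_N(\eps)<\infty$ for every $\eps>0$. Our
main result is the following.

\begin{thm}\label{thm:main}
Let $(p_N)$ be non-degenerate. Suppose that, almost surely, the zeros are
bounded uniformly in $N$ and $\mu_{p_N}$ converges to a deterministic measure
$\mu$. Then the following hold almost surely.
\begin{enumerate}
\item For fixed $t\in\C\setminus\{0\}$, the zero distribution of $\heat_tp_N$
converges to the probability measure $\frac1{2\pi}\Delta\HH_t\mu$.
\item If $k=k(N)\ge1$ and $k/N\to t\in[0,1)$, the zero distribution of
$p_N^{(k)}$ converges to the probability measure
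$\frac1{2\pi(1-t)}\Delta\DD_t\mu$.
\end{enumerate}
If we only assume $\pi_N(\eps)\to0$ for every $\eps>0$, the convergence holds
in probability.
\end{thm}

Non-degeneracy asks for very little randomness. For instance, it holds for
\emph{any} deterministic zeros after each is moved by an independent amount,
uniform in a disk of radius $e^{-\sqrt N}$. It also holds in the next two
situations.

\begin{cor}\label{cor:iid}
Let the zeros of $p_N$ be i.i.d.\ with a compactly supported law $\mu$, and let
$U_\mu$ be finite and continuous. Then both conclusions of Theorem
\ref{thm:main} hold in probability. They hold almost surely if
$\mu(D(x,r))\le Cr^c$ for all $x$ and $r$. In particular:
\begin{enumerate}
\item If $k=o(N)$, the zeros of $p_N^{(k)}$ have the limit $\mu$.
\item If $\mu$ is rotation invariant, $Q$ is the quantile function of its
modulus, and $k/N\to t\in(0,1)$, the limit is the rotation invariant measure
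whose modulus has the law of $Q(u)(1-t/u)$, with $u$ uniform on $(t,1)$.
\end{enumerate}
\end{cor}

The last formula is the prediction of \cite{OS,HK}. For $|\rho|\le1$, let
$\el_\rho$ be the image of the uniform law on the unit disk under
$w\mapsto w+\rho\bar w$. This is the elliptic law, and $\el_1$ is the
semicircle law. Call a random matrix $Y$ \emph{smooth} in either of two cases:
\begin{itemize}
\item its entries are independent, and the real part of each entry has a
bounded density given the imaginary part;
\item it is Hermitian, and the variables $Y_{ii}$, $\Re Y_{ij}$, $\Im Y_{ij}$
($i<j$) are independent and have bounded densities.
\end{itemize}
The bound on the densities must not depend on $i,j,N$.

\begin{cor}\label{cor:univ}
Let $Y_N$ be the $N\times N$ corners of a smooth infinite i.i.d.\ or Wigner
array, with centered entries of variance one and finite fourth moment. Put
$\rho_0=0$ in the i.i.d.\ case and $\rho_0=1$ in the Wigner case. For
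$|\rho|\le1$, the zero distribution of
$\heat_{\rho-\rho_0}\det(w-N^{-1/2}Y_N)$ converges almost surely to $\el_\rho$.
\end{cor}

For the Ginibre matrix we also obtain a rate in the Wasserstein distance $W_1$.

\begin{thm}\label{thm:rate}
Fix $|t|<1$ and let $q_N=\heat_t\det(w-Z_N(1,0))$. With probability at least
$1-CN^{-2}$,
\[
W_1(\mu_{q_N},\el_t)\le C\sqrt{\frac{\log N}{N}} .
\]
\end{thm}

\begin{rem}
Since $\el_t$ has a bounded density, every measure with $N$ atoms is at
distance at least $cN^{-1/2}$ from it. So only the logarithm can be improved.
\end{rem}

Our approach starts from the work of Ghosh and Nishry \cite{GN} on the hole
event, which builds on \cite{ZZ}. They describe a random polynomial, at the
exponential scale, by the supremum of its potential in an external field. They
combine this with the Jacobian of the map from zeros to coefficients, and so
turn a question about zeros into a constrained extremal problem. Theorem
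\ref{thm:rate} follows their scheme closely. For the other results the Jacobian
determinant carries too little information, and we use the Jacobian matrix
itself. Section \ref{sec:idea} explains this, and Section \ref{sec:disc} lists
what we do not prove.

\subsection*{Notation and general remarks}
We write $D(a,r)$ for the open disk with center $a$ and radius $r$, and
\[
U_\mu(w)=\int\log|w-\lambda|\dd\mu(\lambda),\qquad
\Sigma(\mu)=\int U_\mu\dd\mu .
\]
Thus $U_{\mu_p}=\frac1N\log|p|$ for monic $p$ of degree $N$. The coefficient of
$w^k$ in $f$ is denoted by $[w^k]f$. The parameter $N$ in $\heat_t$ stays the
same when $\heat_t$ is applied to a polynomial of lower degree. Positive
constants $C,c$ may depend on anything except $N$.

A deterministic sequence $(p_N)$, indexed by an infinite set of degrees,
\emph{tends to $\mu$} if the $p_N$ are monic, their zeros lie in a fixed
bounded set, and $\mu_{p_N}\to\mu$ weakly.

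\section{Idea of the proof}\label{sec:idea}

\subsection{An extremal problem for contours}
Both operators are given by contour integrals of $p_N$ against an exponential
kernel. Since $|p_N|$ is at most about $e^{NU_\mu}$, each contour gives an
upper bound, namely the supremum of $U_\mu$ in an external field. The best
contour gives $\HH_t\mu$ or $\DD_t\mu$. The difficulty is to rule out
exponentially strong cancellation in the integral, which does occur in the two
deterministic examples above.

\subsection{The Jacobian determinant}
The heat operator preserves Lebesgue measure on the monic polynomials. The
Jacobian of the map from zeros to coefficients is the squared Vandermonde
determinant. Hence the evolved Ginibre zeros have a joint density, and at the
exponential scale it is controlled by their logarithmic energy. Cancellation
lowers the potential and therefore the energy, so it is a rare event that can
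be estimated as in \cite{GN}. This argument needs an explicit density and a
limit flow that conserves energy.

\subsection{The Jacobian matrix}
The columns of the Jacobian matrix are the polynomials
$\partial p/\partial\lambda_a=-p^{[a]}$. We prove, for \emph{every} sequence
that tends to $\mu$, that $p_N$ or one of these columns attains the minimax
bound. The reason is an exact identity, which pairs the contour integrals of
$p$ and the $p^{[a]}$ with integrals of $1/p$ along a transversal path. If all
contours must reach a level $b$, there is a transversal path that stays above
$b$. The integrals of $1/p$ are then small, so one of the others must be large.

Finally, a linear functional of $p$ is an affine function of any one zero, and
of any one matrix entry. If its slope is large, its value is rarely small.

\section{Preliminaries}

\subsection{Integral representations}
For a polynomial $f$ and a $t$-contour $\gamma$ we have
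\begin{equation}\label{eq:heatint}
\heat_tf(z)=\frac1{i\sqrt t}\sqrt{\frac N{2\pi}}
\int_\gamma f(w)\,e^{N(w-z)^2/2t}\dd w .
\end{equation}
On the line $z+i\sqrt t\,\mathbb R$ this is the formula for Gaussian moments,
and Cauchy's theorem allows us to move the contour.

\begin{lem}\label{lem:walsh}
If $p$ is monic of degree $N$ with zeros in $\{|w|\le R\}$, then the zeros of
$\heat_tp$ lie in $\{|w|\le R+2\sqrt{|t|}\}$.
\end{lem}
\begin{proof}
The value $\heat_tp(z)$ is a symmetric multi-affine function of the zeros. By
the Grace--Walsh--Szeg\H{o} coincidence theorem (\cite[Ch.~3]{RS}), it equals
the value at $z-\lambda$ of $\heat_t(w^N)$, for some $|\lambda|\le R$. This
rescaled Hermite polynomial has its zeros in $\sqrt t\,[-2,2]$.
\end{proof}

\subsection{Subharmonic functions}
We use the following facts from \cite[Theorem 4.1.9]{Hor}. Let $u_N$ be
subharmonic on $\C$ and locally uniformly bounded above. If $u_N$ converges to
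a subharmonic $u\not\equiv-\infty$, almost everywhere or as distributions, then
it converges in $L^1_{\rm loc}$. Moreover,
\begin{equation}\label{eq:hartogs}
\limsup_N\,\sup_K(u_N+f)\le\sup_K(u+f)
\end{equation}
for every compact $K$ and every continuous $f$ on $K$. In particular, if
$(p_N)$ tends to $\mu$, then $U_{\mu_{p_N}}\to U_\mu$ in $L^1_{\rm loc}$.

We also need a minimum modulus estimate of classical type.

\begin{lem}\label{lem:circle}
Let $(p_N)$ tend to $\mu$, and let $b<U_\mu(w)$. For every sufficiently small
$\delta>0$ and all $N\ge N_0(\delta)$, there is $r\in[\delta,2\delta]$ with the
following property. The circle $|\zeta-w|=r$ is at distance at least $N^{-2}$
from the zeros of $p_N$, and $|p_N|\ge e^{Nb}$ on it.
\end{lem}
\begin{proof}
On this circle $\frac1N\log|p_N|$ is at least
$m_N(r)=\int\log\big||\lambda-w|-r\big|\dd\mu_{p_N}(\lambda)$. The function
$\kappa_\delta(x)=\frac1\delta\int_\delta^{2\delta}\log|x-r|\dd r$ is
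continuous, so
\[
\frac1\delta\int_\delta^{2\delta}m_N(r)\dd r\longrightarrow
\int\kappa_\delta(|\lambda-w|)\dd\mu(\lambda).
\]
The difference $\kappa_\delta(x)-\log x$ depends only on $x/\delta$, is bounded
below, and tends to $0$ as $\delta\to0$. By Fatou's lemma, the limit above
exceeds $b$ when $\delta$ is small. Now $m_N\le C$, and the radii within
$N^{-2}$ of some $|\lambda_a-w|$ form a set of measure at most $2/N$. So for
large $N$ some other radius satisfies $m_N(r)\ge b$.
\end{proof}

\subsection{Non-degenerate ensembles}

\begin{lem}\label{lem:indep}
If the zeros of $p_N$ are independent, then
$\pi_N(\eps)\le\sum_a\sup_x\PP[\lambda_a\in D(x,e^{-\eps N})]$.
\end{lem}
\begin{proof}
We have $\ell(p)=\ell(wp^{[a]})-\lambda_a\ell(p^{[a]})$, and $p^{[a]}$ is
independent of $\lambda_a$. The inequality
$|\ell(p^{[a]})|>e^{\eps N}|\ell(p)|$ therefore confines $\lambda_a$ to a disk
of radius $e^{-\eps N}$ determined by the other zeros.
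\end{proof}

\begin{lem}\label{lem:matrix}
Let $M=A+\kappa N^{-1/2}Y$, where $Y$ is smooth, $A$ is independent of $Y$, and
$\kappa\ne0$ is fixed. For a linear functional $\ell$, put
$F(M)=\ell(\det(\cdot-M))$, and let $\partial_{ij}$ be the complex derivative
in the entry $M_{ij}$. Then, uniformly in $\ell$,
\begin{equation}\label{eq:grad}
\PP\Big[\max_{i,j}|\partial_{ij}F(M)|>T|F(M)|\Big]\le CN^{5/2}/T,\qquad T>0 .
\end{equation}
The characteristic polynomials of such matrices are non-degenerate.
\end{lem}
\begin{proof}
Let $x$ be the real part of an entry of $Y$ or, in the Hermitian case, its real
or imaginary part. Condition on all the other independent variables. Then $F$
is a polynomial in $x$ of degree at most two. So $|\partial_xF|>T'|F|$ forces
$x$ to lie within $2/T'$ of one of two points, which has probability at most
$C/T'$. Up to a unimodular factor, $\partial_xF$ equals
$\kappa N^{-1/2}\partial_{ij}F$ or
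$\kappa N^{-1/2}(\partial_{ij}\pm\partial_{ji})F$, and in the second case both
signs occur. A union bound gives \eqref{eq:grad}.

If $v$ is a unit eigenvector for $\lambda_a$, then
$p^{[a]}(w)=v^*\operatorname{adj}(w-M)v$. Applying $\ell$ to the entries of the
adjugate gives the numbers $-\partial_{ij}F$. Hence
$|\ell(p^{[a]})|\le N\max_{i,j}|\partial_{ij}F|$, and
$\pi_N(\eps)\le CN^{7/2}e^{-\eps N}$.
\end{proof}

Since $\alpha\ne0$, the lemma applies to $X_N+Z_N(s,\rho)$ for all
$|\rho|\le s$, with $Y=\sqrt N\,W$.

\section{The size of the evolved polynomial - Upper bound}

\begin{lem}\label{lem:upper}
Let $u_N$ be subharmonic functions with $u_N(w)\le\log(|w|+C)$ and
$u_N\to U_\mu$ in $L^1_{\rm loc}$. For every $z$ and every $t$-contour $\gamma$,
\[
\limsup_N\frac1N\log\int_\gamma e^{Nu_N(w)}\big|e^{N(w-z)^2/2t}\big|\,|\mathrm dw|
\le\sup_{w\in\gamma}\Big\{U_\mu(w)+\Re\frac{(w-z)^2}{2t}\Big\}.
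\]
\end{lem}
\begin{proof}
Let $b$ exceed the right-hand side. Outside a compact part of $\gamma$ we have
$\log(|w|+C)+\Re\frac{(w-z)^2}{2t}\le b-|w|$, so the two ends contribute at
most $Ce^{Nb}$. By \eqref{eq:hartogs}, so does the compact part when $N$ is
large.
\end{proof}

\begin{prop}\label{prop:upper}
Let $(p_N)$ tend to $\mu$. For every $z$, with $t$ and $k$ as in the respective
parts of Theorem \ref{thm:main},
\[
\limsup_N\frac1N\log|\heat_tp_N(z)|\le\HH_t\mu(z),\qquad
\limsup_N\frac1N\log\frac{|p_N^{(k)}(z)|}{k!}\le\DD_t\mu(z).
\]
\end{prop}
\begin{proof}
The first bound follows from \eqref{eq:heatint} and Lemma \ref{lem:upper}. The
second follows from Cauchy's formula on a curve around $z$ and
\eqref{eq:hartogs}.
\end{proof}

\section{The size of the evolved polynomial - Lower bound}

Let $(p_N)$ tend to $\mu$. We call $z$ a \emph{good point} if
$U_{\mu_{p_N}}(z)\to U_\mu(z)>-\infty$, and $z$ is at distance at least
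$N^{-2}$ from the zeros of $p_N$ for all large $N$. For a functional $\ell$ put
\[
S_N(\ell)=|\ell(p_N)|+\max_a|\ell(p_N^{[a]})| .
\]
The goal of this section is the following deterministic estimate.

\begin{prop}\label{prop:lower}
Let $t$ and $k$ be as in the respective parts of Theorem \ref{thm:main}.
\begin{enumerate}
\item If $z\in\C$ and $\ell(f)=\heat_tf(z)$, then
$\liminf_N\frac1N\log S_N(\ell)\ge\HH_t\mu(z)$.
\item If $z$ is good and $\ell(f)=f^{(k)}(z)/k!$, then
$\liminf_N\frac1N\log S_N(\ell)\ge\DD_t\mu(z)$.
\end{enumerate}
\end{prop}

By an affine change of variable we may take $z=0$ in both parts, and $t=1$ in
the first.

\subsection{Two identities}
In the next lemma, $\Gamma$ is a piecewise smooth path that avoids the zeros of
$p$. The formulas are related to the double contour integrals of Br\'ezin and
Hikami \cite{BH}, and to the twisted period relations of \cite{CM}.

\begin{lem}\label{lem:identity}
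Let $p$ be monic of degree $N$.
\begin{enumerate}
\item Put $h(w)=p(w)e^{Nw^2/2}$ and
$L(f)=\int_{-i\infty}^{i\infty}f(w)e^{Nw^2/2}\dd w$. If $\Gamma$ runs from left
to right and both its ends are horizontal rays, then
\begin{equation}\label{eq:id1}
N L(p)\int_\Gamma\frac{\mathrm d\zeta}{h(\zeta)}
-\sum_aL(p^{[a]})\int_\Gamma\frac{\mathrm d\zeta}{h(\zeta)(\zeta-\lambda_a)}=2\pi i .
\end{equation}
\item Let $1\le k<N$ and $p(0)\ne0$. If $\Gamma$ starts at $0$ and ends with a
radial ray to infinity, then
\begin{equation}\label{eq:id2}
\sum_a\lambda_a\,[w^{k-1}]p^{[a]}
\int_\Gamma\frac{\zeta^{k-1}\dd\zeta}{p(\zeta)(\zeta-\lambda_a)}=-1 .
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
In the second case put $h(w)=p(w)w^{-k}$. In both cases $1/h$ vanishes at the
two ends of $\Gamma$. For $w\notin\Gamma$ define
\[
F(w)=h(w)\int_\Gamma\frac{\mathrm d\zeta}{h(\zeta)(\zeta-w)} .
\]
By the Plemelj formula, $F$ jumps by $2\pi i$ when $w$ crosses the far part of
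the terminal ray from its right side to its left. Differentiating, and
integrating by parts in $\zeta$, we get
\[
F'(w)=h(w)\int_\Gamma\frac{(h'/h)(w)-(h'/h)(\zeta)}{\zeta-w}\,
\frac{\mathrm d\zeta}{h(\zeta)} .
\]
Put $J_a=\int_\Gamma\frac{\mathrm d\zeta}{h(\zeta)(\zeta-\lambda_a)}$.

In the first case $(h'/h)(w)=Nw+\sum_a(w-\lambda_a)^{-1}$. Hence $F'$ agrees
off $\Gamma$ with the entire function
\[
G(w)=e^{Nw^2/2}\Big(\sum_aJ_a\,p^{[a]}(w)-Np(w)\int_\Gamma\frac{\mathrm d\zeta}{h(\zeta)}\Big).
\]
Integrate $G$ upward along a vertical line far to the right. This line crosses
$\Gamma$ once, and $F$ tends to zero at both its ends. So the integral equals
$-2\pi i$. Moving the line to the imaginary axis gives \eqref{eq:id1}.

In the second case $(h'/h)(w)=\sum_a(w-\lambda_a)^{-1}-k/w$. With
$J_0=\int_\Gamma\frac{\mathrm d\zeta}{h(\zeta)\zeta}$, the function $F'$ agrees
off $\Gamma$ with
\[
G(w)=w^{-k}\sum_aJ_a\,p^{[a]}(w)-kJ_0\,w^{-k-1}p(w).
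\]
A large circle crosses $\Gamma$ once, so the integral of $G$ over it is
$-2\pi i$. Thus $G$ has residue $-1$ at the origin. Since $p'=\sum_ap^{[a]}$,
we have $k[w^k]p=\sum_a[w^{k-1}]p^{[a]}$. The residue is therefore
$\sum_a(J_a-J_0)[w^{k-1}]p^{[a]}$, which is the left side of \eqref{eq:id2}.
\end{proof}

\subsection{Chains of disks}
A \emph{chain} is a finite sequence of open disks in which consecutive disks
intersect. We use two elementary facts of plane topology.

First, let a compact set $K$ lie in a closed vertical strip and be covered by
finitely many open disks. Then either some chain of these disks joins the two
sides of the strip, or some $1$-contour in the strip misses $K$. Indeed,
suppose there is no such chain. Let $K_-$ be the part of $K$ covered by the
disks that can be reached from the left side. The sets
$K_-\cup\{\text{left side}\}$ and $(K\setminus K_-)\cup\{\text{right side}\}$
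are closed and at positive distance from each other. The boundary of the union
of the squares of a fine grid that meet the first set contains the required
contour. In the same way, let $0\in K\subset\overline{D(0,R)}$. Then either a
chain joins $0$ to the circle $|w|=R$, or a polygonal Jordan curve around $0$
in $D(0,R)$ misses $K$.

Second, in a shortest joining chain no disk contains a neighboring disk. Hence
consecutive boundary circles intersect, and the union of the circles is
connected.

\subsection{The heat flow}
Put $\phi(w)=U_\mu(w)+\frac12\Re w^2$, and fix $b<\HH_1\mu(0)$ and $\eps>0$.
Choose $R$ so that all the zeros lie in $D(0,R-1)$. Since $\phi$ is upper
semicontinuous, the set
\[
K=\{w:\ |\Re w|\le R,\ \phi(w)\ge b\}
\]
is compact. It meets every $1$-contour in the strip $|\Re w|\le R$.

Apply Lemma \ref{lem:circle} at each $w\in K$. We obtain $\delta_w>0$ such
that, for large $N$, on some circle about $w$ with radius in
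$[\delta_w,2\delta_w]$,
\begin{equation}\label{eq:goodcircle}
|h(\zeta)|\ge e^{N(b-\eps)},\qquad \min_a|\zeta-\lambda_a|\ge N^{-2}.
\end{equation}
Here $h=p_Ne^{Nw^2/2}$. Finitely many of the disks $D(w,\delta_w)$ cover $K$.
For large $N$, replace each of them by the larger disk bounded by its circle
\eqref{eq:goodcircle}. Some chain of these disks joins the two sides of the
strip. So there is a path from one side to the other, made of arcs of the
circles, whose length is bounded independently of $N$.

Extend this path by horizontal rays to obtain $\Gamma$. On these rays every
$|\zeta-\lambda_a|$ is at least $1$ and increases outward. Hence
$|h(\zeta)|\ge e^{N(b-\eps)}e^{N((\Re\zeta)^2-R^2)/2}$ there, and
\[
\int_\Gamma\frac{|\mathrm d\zeta|}{|h(\zeta)|}\le Ce^{-N(b-\eps)} .
\]
By \eqref{eq:heatint}, $|L(f)|=\sqrt{2\pi/N}\,|\ell(f)|$. So \eqref{eq:id1}
gives $1\le CN^3e^{-N(b-\eps)}S_N(\ell)$. This proves the first part of
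Proposition \ref{prop:lower}.

\subsection{Repeated differentiation}
Put $\phi(w)=U_\mu(w)-t\log|w|$ and $h=p_Nw^{-k}$. Fix $b<\DD_t\mu(0)$ and
$\eps>0$. We look for a path $\Gamma$ such that, for every $a$,
\begin{equation}\label{eq:goal}
\int_\Gamma\frac{|\zeta|^{k-1}\,|\mathrm d\zeta|}{|p_N(\zeta)|\,|\zeta-\lambda_a|}
\le CN^4e^{-N(b-\eps)} .
\end{equation}

\emph{The part near infinity.} Choose $R$ so that all the zeros lie in
$D(0,R/2)$, and $2^{-N}R^{N-k}\ge e^{Nb}$ for large $N$. This is possible since
$t<1$. For $|\zeta|\ge R$ the integrand is then at most
$2e^{-Nb}|\zeta|^{-2}$.

\emph{The part near the origin.} Let $\delta_0>0$ be small, and let $I$ be the
set of indices with $|\lambda_a|\le\sqrt{\delta_0}$. Since $U_\mu(0)>-\infty$,
the measure $\mu$ has no atom at $0$. So $|I|\le\eps N/4$ for small $\delta_0$
and large $N$. The mean of $-\log|\sin\theta|$ is $\log2$. By Markov's
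inequality and a union bound, there is an angle $\theta$ with
\[
\prod_{a\in I}|\sin(\theta-\arg\lambda_a)|\ge4^{-|I|},\qquad
\min_a|\sin(\theta-\arg\lambda_a)|\ge N^{-2}.
\]
On the ray of angle $\theta$ we have
$|\zeta-\lambda_a|\ge|\lambda_a|\,|\sin(\theta-\arg\lambda_a)|$. As $0$ is a
good point, on the part $|\zeta|\le2\delta_0$ of this ray we get
\[
|p_N(\zeta)|\ge|p_N(0)|\,4^{-|I|}(1-2\sqrt{\delta_0})^N\ge e^{N(U_\mu(0)-\eps)},
\qquad|\zeta-\lambda_a|\ge N^{-4}.
\]
By Lemma \ref{lem:circle}, the same two bounds hold on a circle about $0$ with
radius in $[\delta_0,2\delta_0]$. On the segment and on this circle, the
integrand in \eqref{eq:goal} is at most
\[
N^4(2\delta_0)^{k-1}e^{-N(U_\mu(0)-\eps)}\le N^4e^{-N(b-\eps)} .
\]
For $t>0$ the last inequality holds when $\delta_0$ is small. For $t=0$ it
holds because $\DD_0\mu=U_\mu$, by the maximum principle and upper
semicontinuity.

\emph{The middle part.} The set $K=\{0\}\cup\{0<|w|\le R:\ \phi(w)\ge b\}$ is
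compact, and it meets every polygonal Jordan curve around $0$ in $D(0,R)$. For
$w\in K\setminus\{0\}$, Lemma \ref{lem:circle} gives $\delta_w<|w|/4$ and
circles on which \eqref{eq:goodcircle} holds for the present $h$. Take a finite
cover of $K$ by the disks $D(w,\delta_w)$, and enlarge the disks to these
circles as before. Only the disk centered at $0$ contains $0$. A shortest chain
from $0$ to $|w|=R$ therefore starts with this disk.

Let $\Gamma$ follow the ray of angle $\theta$ up to the first circle, then arcs
of the circles up to a point with $|\zeta|\ge R$, and then a radial ray. This
path satisfies \eqref{eq:goal}. Finally,
\[
[w^{k-1}]p_N^{[a]}=\ell(p_N)+\lambda_a\ell(p_N^{[a]}),
\]
so \eqref{eq:id2} gives $1\le CN^5e^{-N(b-\eps)}S_N(\ell)$. Proposition
\ref{prop:lower} is proved. \qed

\section{The limiting distribution of the zeros}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:main}
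Let $\ell_{N,z}$ be one of the two functionals in Proposition
\ref{prop:lower}. By the Borel--Cantelli lemma and Fubini's theorem, the
following holds almost surely. For almost every $z$ and every $\eps>0$,
\begin{equation}\label{eq:nd}
\max_a|\ell_{N,z}(p_N^{[a]})|\le e^{\eps N}|\ell_{N,z}(p_N)|
\qquad\text{for all large }N .
\end{equation}
Fix such an outcome, for which also $(p_N)$ tends to $\mu$. The rest of the
argument is deterministic.

Let $q_N$ be $\heat_tp_N$, or the monic multiple of $p_N^{(k)}$. Its zeros are
bounded, by Lemma \ref{lem:walsh} or the Gauss--Lucas theorem. Every
subsequence has a further subsequence along which $\mu_{q_N}$ converges to a
probability measure $\nu$, and along which $U_{\mu_{q_N}}\to U_\nu$ and
$U_{\mu_{p_N}}\to U_\mu$ almost everywhere. The $N^{-2}$-neighborhoods of the
zeros of $p_N$ have summable areas. So almost every point is good for this
subsequence.

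Propositions \ref{prop:upper} and \ref{prop:lower}, together with
\eqref{eq:nd}, now show that almost everywhere
\begin{equation}\label{eq:limit}
U_\nu=\HH_t\mu,\qquad\text{respectively}\qquad
(1-t)U_\nu=\DD_t\mu-\lim_N\frac1N\log\binom Nk .
\end{equation}
Thus $\nu$ does not depend on the subsequence, and it is the measure in the
theorem.

If we only know that $\pi_N(\eps)\to0$, every sequence of degrees has a
subsequence along which $\sum\pi_N(\eps)<\infty$ for all $\eps$. This gives
convergence in probability. \qed

\subsection{Rotation invariant measures - Proof of Corollary \ref{cor:iid}}
Put $\omega(r)=\sup_x\mu(D(x,r))$. Lemma \ref{lem:indep} gives
$\pi_N(\eps)\le N\omega(e^{-\eps N})$, which is summable if $\omega(r)\le Cr^c$.
If $U_\mu$ is continuous, the smeared potentials
$U^\delta(x)=\int\log\max(|x-\lambda|,\delta)\dd\mu(\lambda)$ decrease to
$U_\mu$ uniformly as $\delta\to0$, by Dini's theorem. Since
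\[
\tfrac12\mu(D(x,r))\log(1/r)\le U^{\sqrt r}(x)-U_\mu(x),\qquad r<1,
\]
we get $\omega(r)\log(1/r)\to0$, and so $\pi_N(\eps)\to0$. Hence Theorem
\ref{thm:main} applies. Part (1) follows from $\DD_0\mu=U_\mu$.

Now let $\mu$ be rotation invariant, $t\in(0,1)$ and $x>0$. Every curve around
$x$ meets the ray $(x,\infty)$. On a circle $|w|=r>x$, the function
$U_\mu(w)-t\log|w-x|$ is largest at $w=r$. Approximating circles by polygons,
we conclude that
\[
\DD_t\mu(x)=\min_{r>x}\{U_\mu(r)-t\log(r-x)\}.
\]
The right derivative in $r$ of the expression in braces is
\[
\frac1r\Big(\mu\big(\overline{D(0,r)}\big)-\frac{tr}{r-x}\Big),
\]
and the bracket is strictly increasing in $r$. So the minimizer is unique, and
$(\DD_t\mu)'(x)=t/(r-x)$ at the minimizer $r$.

For $u\in(t,1)$ and $x=Q(u)(1-t/u)$, the minimizer is $r=Q(u)$. This gives
$x(\DD_t\mu)'(x)=u-t$. Therefore the limit measure assigns mass $(u-t)/(1-t)$
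to $D(0,x)$, which proves part (2). \qed

\subsection{The heat flow for small times}
For regular measures and small $t$, the minimax reduces to the transport rule
predicted in \cite{HH,HHJK1}.

\begin{prop}\label{prop:transport}
Suppose that $m=2\partial U_\mu$ is $\Lambda$-Lipschitz and $0<|t|<1/\Lambda$.
Put $T(w)=w+tm(w)$. Then
\begin{equation}\label{eq:saddle}
\HH_t\mu(T(w))=U_\mu(w)+\tfrac12\Re\big(t\,m(w)^2\big),
\end{equation}
and $\frac1{2\pi}\Delta\HH_t\mu$ is the image of $\mu$ under $T$.
\end{prop}
\begin{proof}
By rotation, assume $t>0$. The map $T$ is an orientation preserving
bi-Lipschitz homeomorphism of $\C$. Let $z=T(w_*)$ and
$\phi(w)=U_\mu(w)+\Re\frac{(w-z)^2}{2t}$. Then $\nabla\phi(w_*)=0$. Since
$\nabla U_\mu$ is $\Lambda$-Lipschitz, for real $y$ we have
\begin{equation}\label{eq:concave}
\phi(w_*+iy)\le\phi(w_*)-\tfrac12(t^{-1}-\Lambda)y^2,\qquad
\phi(w_*+y)\ge\phi(w_*).
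\end{equation}
The vertical line through $w_*$ is a $t$-contour, and every $t$-contour meets
the horizontal line through $w_*$. This proves \eqref{eq:saddle}.

As $w_*$ is a critical point of $\phi$, differentiation in $z$ gives
$2\partial\HH_t\mu=m\circ T^{-1}$. The pullback under $T$ of the form
$\mathrm d(m\circ T^{-1})\wedge\mathrm dz$ is
\[
\mathrm dm\wedge(\mathrm dw+t\,\mathrm dm)=\mathrm dm\wedge\mathrm dw .
\]
These two forms are $2\pi i$ times the measures $\frac1{2\pi}\Delta\HH_t\mu$
and $\mu$, respectively.
\end{proof}

For $\mu=\el_0$ we have $m(w)=\bar w$ in the unit disk and $m(w)=1/w$ outside
it. So $\Lambda=1$, and the limit at time $t$ is $\el_t$ for $|t|<1$.

\section{Gaussian matrices}

\subsection{Second moments}
The next identity is due to Hall and Ho \cite{HH}. We include a short proof.

\begin{lem}\label{lem:second}
In the setting of Theorem \ref{thm:HH}, $\E|q_N(z)|^2=\E|p_{1,N}(z)|^2$.
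\end{lem}
\begin{proof}
The entries of $Z=Z_N(s,\rho)$ satisfy
\[
\E Z_{ij}\overline{Z_{kl}}=\tfrac sN\delta_{ik}\delta_{jl},\qquad
\E Z_{ij}Z_{kl}=\tfrac\rho N\delta_{il}\delta_{jk}.
\]
By Wick's formula, for a holomorphic polynomial $F$ of the entries,
\[
\E|F(X+Z)|^2=\exp\Big(\frac sN\sum_{i,j}\partial_{ij}\bar\partial_{ij}\Big)
\Big|\exp\Big(\frac\rho{2N}\sum_{i,j}\partial_{ij}\partial_{ji}\Big)F\Big|^2(X).
\]
On the determinant we have $\partial_{ii}^2=0$ and
$\partial_{ij}\partial_{ji}=-\partial_{ii}\partial_{jj}$. Hence
$\sum\partial_{ij}\partial_{ji}$ acts on $\det(z-M)$ as $-\partial_z^2$. For
$F(M)=\heat_t\det(z-M)$, the inner exponential thus yields
$\heat_{t+\rho}\det(z-M)$. So the expectation depends on $t$ and $\rho$ only
through $t+\rho$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:HH}}
Put $t=\rho_1-\rho_0$ and $u_{j,N}(w)=\frac1{2N}\log\E|p_{j,N}(w)|^2$. These
functions are subharmonic. They are at most $\log(|w|+C)$, since
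$\E\|Z_N\|^{2N}\le C^{2N}$ by Gaussian concentration.

We use Lemma \ref{lem:det} of the appendix, Lemma \ref{lem:second} with
Markov's inequality, and Lemma \ref{lem:matrix}. Together with the
Borel--Cantelli lemma and Fubini's theorem, they show that almost surely the
matrices have bounded norms and, for almost every $z$:
\begin{enumerate}
\item[(a)] $U_{\mu_{p_{j,N}}}(z)-u_{j,N}(z)\to0$ for $j=0,1$;
\item[(b)] $\limsup_N\big(U_{\mu_{q_N}}(z)-u_{1,N}(z)\big)\le0$;
\item[(c)] condition \eqref{eq:nd} holds for $p_{0,N}$.
\end{enumerate}
Fix such an outcome. Take any subsequence along which $\mu_{p_{0,N}}\to\mu$,
$\mu_{p_{1,N}}\to\mu'$ and $\mu_{q_N}\to\nu$, with almost everywhere
convergence of the potentials. It suffices to show that $\nu=\mu'$. By (a),
$u_{0,N}\to U_\mu$ and $u_{1,N}\to U_{\mu'}$ almost everywhere, and hence in
$L^1_{\rm loc}$. If $t=0$, then $u_{0,N}=u_{1,N}$ and we are done. Assume
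$t\ne0$.

By (b), $U_\nu\le U_{\mu'}$ almost everywhere. By (c) and the deterministic
argument of Section \ref{sec:main}, $U_\nu=\HH_t\mu$ almost everywhere.
Finally, Lemma \ref{lem:second}, \eqref{eq:heatint} and Minkowski's inequality
give, for every $t$-contour $\gamma$,
\[
e^{Nu_{1,N}(z)}=\big(\E|q_N(z)|^2\big)^{1/2}\le\sqrt{\frac N{2\pi|t|}}
\int_\gamma e^{Nu_{0,N}(w)}\big|e^{N(w-z)^2/2t}\big|\,|\mathrm dw| .
\]
By Lemma \ref{lem:upper}, $U_{\mu'}\le\HH_t\mu$ almost everywhere. Altogether
\[
U_{\mu'}\le\HH_t\mu=U_\nu\le U_{\mu'},
\]
so $\nu=\mu'$. This proves the first assertion.

Now let the $X_N$ be Hermitian with convergent spectral distributions. The
spectral distribution of the Hermitian matrix $X_N+Z_N(s,s)$ converges almost
surely to a deterministic limit (\cite{Pas}). Apply Theorem \ref{thm:main} and
the first assertion with $\rho_0=s$. They show that $\mu_{p_{1,N}}$ has a
deterministic almost sure limit for every $\rho_1$. By the first assertion for
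general $\rho_0$, the measures $\mu_{q_N}$ have the same limit. \qed

\begin{proof}[Proof of Corollary \ref{cor:univ}]
Almost surely the norms of $N^{-1/2}Y_N$ are bounded, and the spectral
distributions converge to $\el_{\rho_0}$ (\cite{BS}). We may assume
$\rho\ne\rho_0$. By Lemma \ref{lem:matrix} and Theorem \ref{thm:main}, the
evolved zeros have the same limit as in the Gaussian case. By Theorem
\ref{thm:HH}, this is the limiting spectral distribution of $Z_N(1,\rho)$. That
distribution is $\el_\rho$: for $|\rho|=1$ by Wigner's theorem, and for
$|\rho|<1$ by Theorem \ref{thm:HH} and Proposition \ref{prop:transport}.
\end{proof}

\subsection{The rate of convergence - Proof of Theorem \ref{thm:rate}}
We follow the scheme of \cite{GN}. By rotation invariance we may assume
$0\le t<1$. Write $p=\sum a_kw^k$ for the Ginibre characteristic polynomial,
$q=\heat_tp$ and $U_t=U_{\el_t}$. By \eqref{eq:limit} and Proposition
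\ref{prop:transport}, $U_t$ is $1$-Lipschitz, and for $t>0$ it equals
$\HH_t\el_0$. Integrating \eqref{eq:saddle} against $\el_0$ gives
$\Sigma(\el_t)=\Sigma(\el_0)=-\frac14$.

\subsubsection*{A regular event}
The zeros $\underline\lambda$ of $p$, in random order, have the density
(\cite{Gin})
\[
A_N|\Delta(\underline\lambda)|^2e^{-N\sum|\lambda_a|^2},\qquad
A_N^{-1}=\pi^NN^{-N(N+1)/2}\prod_{j\le N}j!,
\]
where $\Delta$ is the Vandermonde determinant. Stirling's formula gives
$\log A_N=\frac34N^2+O(N\log N)$. By homogeneity, $N\sum|\lambda_a|^2$ has the
Gamma law with shape $N(N+1)/2$. Distinct principal minors of the Ginibre
matrix are orthogonal, so $\E|a_k|^2=N!\,N^{k-N}/k!$. Hence, outside an event
of probability $CN^{-2}$,
\[
\max_a|\lambda_a|\le3,\qquad
N\sum_a|\lambda_a|^2\ge\tfrac12N^2-N\log N,\qquad
|a_k|^2\le N^4\E|a_k|^2\ \text{ for all }k .
\]
Call this event $E_{\rm reg}$.

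We have $\E|a_k|^2|w|^{2k}\le3\sqrt N\,e^{2NU_0(w)}$ for all $k$ and $w$. So
$|p|\le CN^4e^{NU_0}$ on $E_{\rm reg}$. Integrating along the vertical line in
\eqref{eq:concave}, we get
\begin{equation}\label{eq:sup}
|q(z)|\le CN^4(1-t)^{-1/2}e^{NU_t(z)},\qquad z\in\C .
\end{equation}

\subsubsection*{The joint density of the evolved zeros}
The map from zeros to coefficients has real Jacobian $|\Delta|^2$. The operator
$\heat_t$ is triangular with unit diagonal, so it preserves Lebesgue measure on
the monic polynomials. Therefore the zeros $\underline z$ of $q$ have the
density
\[
f(\underline z)=A_N|\Delta(\underline z)|^2e^{-N\sum|\lambda_a|^2},
\]
where $\underline\lambda$ are the zeros of $\heat_{-t}q$.

Let $\nu$ be obtained from $\mu_q$ by spreading each atom uniformly over a
circle of radius $N^{-2}$. By subharmonicity,
$\log|\Delta(\underline z)|^2\le N^2\Sigma(\nu)+2N\log N$. On $E_{\rm reg}$,
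\eqref{eq:sup} gives $\sup(U_\nu-U_t)\le C\log N/N$, and so
\[
\Sigma(\nu)+\tfrac14=\Sigma(\nu-\el_t)+2\int(U_\nu-U_t)\dd\el_t
\le\Sigma(\nu-\el_t)+\frac{C\log N}N .
\]
Consequently, on $E_{\rm reg}$,
\[
f(\underline z)\le\exp\big(N^2\Sigma(\nu-\el_t)+CN\log N\big).
\]
By Lemma \ref{lem:walsh}, on this event $\underline z$ lies in a set of volume
$C^N$. Integrating, we find a constant $B$ such that
$-\Sigma(\nu-\el_t)\le B\log N/N$ with probability at least $1-CN^{-2}$.

\subsubsection*{Linear statistics}
For compactly supported probability measures $\nu,\nu'$ of finite energy, and
$\varphi\in C^2_c(\C)$, we have (\cite[Section 3.4]{GN})
\[
\Big|\int\varphi\dd(\nu-\nu')\Big|^2\le
\frac1{2\pi}\|\nabla\varphi\|_{L^2}^2\,\big(-\Sigma(\nu-\nu')\big).
\]
Our measures are supported in $D(0,6)$. After subtracting a constant, cutting
off and mollifying, any $1$-Lipschitz test function has
$\|\nabla\varphi\|_{L^2}\le C$. Hence $W_1(\nu,\el_t)\le C\sqrt{\log N/N}$.
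Since $W_1(\nu,\mu_q)\le N^{-2}$, the theorem follows. \qed

\section{Discussion}\label{sec:disc}

\subsection{Beyond the first singularity}
In the range of Proposition \ref{prop:transport}, the function $u=\HH_t\mu$
solves the equation $\partial_tu=-(\partial_zu)^2$, which underlies the
heuristics of \cite{HH}. Once the characteristics cross, the equation alone no
longer determines $u$. Theorem \ref{thm:main} shows that randomness selects the
minimax solution. This recalls the variational solutions of real
Hamilton--Jacobi equations (\cite{Cha}).

\subsection{Special cases}
Two of our conclusions need much less than the general theorem, and we claim no
priority for them. When the target spectrum lies on a segment, as in the
passage from the Ginibre matrix to the semicircle law, an upper bound on the
potential and the maximum principle already determine the limit. When $\mu$ is
rotation invariant, the problem is essentially one-dimensional. Neither
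simplification is available for the passage from the GUE to the circular law,
or for a general planar measure.

\subsection{What remains open}
Hall and Ho also state a multiplicative conjecture, for Brownian motion on the
general linear group. We do not prove it. In Theorem \ref{thm:HH} the bound on
$\|X_N\|$ excludes outliers that escape to infinity. Our verification of
non-degeneracy does not cover matrices with discrete entries, or i.i.d.\ zeros
whose law has atoms. Propositions \ref{prop:upper} and \ref{prop:lower} do hold
for every compactly supported $\mu$, so in these last two cases only the
anti-concentration estimate is missing.

\appendix
\section{The determinant of a deformed Gaussian matrix}

The following estimate combines standard arguments (compare \cite{Sni,TV}). We
give the proof because we need the degenerate case $|\rho|=s$.

\begin{lem}\label{lem:det}
Let $H=A+Z_N(s,\rho)$, where $A$ is any deterministic complex matrix. With
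probability at least $1-CN^{-2}$,
\[
\Big|\log|\det H|-\tfrac12\log\E|\det H|^2\Big|\le CN^{2/3}\log N ,
\]
where $C$ depends only on $s$.
\end{lem}
\begin{proof}
The upper bound for $\log|\det H|$ is Markov's inequality. For the lower bound,
let $\sigma_1\ge\dots\ge\sigma_N$ be the singular values of $H$. Put
$\eta=N^{-1/3}$ and $\Phi=\frac12\sum_i\log(\sigma_i^2+\eta^2)$.

The function $\Phi$ is $\sqrt N/(2\eta)$-Lipschitz in the Hilbert--Schmidt
norm. It is therefore $C/\eta$-Lipschitz in the underlying standard Gaussian
variables. By Gaussian concentration, with probability at least
$1-e^{-cN^{2/3}}$,
\[
\tfrac12\log\E|\det H|^2\le\tfrac12\log\E e^{2\Phi}
\le\E\Phi+C\eta^{-2}\le\Phi+CN^{2/3}.
\]
It remains to bound
\[
\Phi-\log|\det H|=\tfrac12\sum_i\log\big(1+\eta^2\sigma_i^{-2}\big).
\]
Put $n=\lceil N^{2/3}\rceil$. Apply \eqref{eq:grad} with $\ell(f)=f(0)$ and
$T=N^5$. By Cramer's rule, $\sigma_N\ge N^{-6}$ with probability at least
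$1-CN^{-5/2}$. The last $n$ terms of the sum then contribute at most
$Cn\log N$.

Let $H'$ consist of the first $N-n$ rows of $H$, and let $d_i$ be the distance
from its $i$-th row to the span of its other rows. By interlacing and the
negative second moment identity (\cite[Lemma A.4]{TV}),
\[
\sum_{i\le N-n}\sigma_i^{-2}\le\operatorname{tr}(H'H'^*)^{-1}=\sum_{i\le N-n}d_i^{-2}.
\]
Deleting the $i$-th coordinate of every row can only decrease $d_i$. After the
deletion, row $i$ is independent of the other rows. Its entries are
independent, shifted, circular complex Gaussians of variance $s/N$. The other
rows span a subspace of codimension at least $n$ in $\C^{N-1}$.

Hence $Nd_i^2/s$ stochastically dominates a Gamma variable of shape $n$. So
$d_i^2\ge sn/(2N)$ for all $i$, with probability at least $1-Ne^{-cn}$. The
first $N-n$ terms then contribute at most $C\eta^2N^2/n\le CN^{2/3}$.
\end{proof}

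\end{document}
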